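# A short proof of the Yau–Tian–Donaldson conjecture for singular Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof that every K-polystable $\mathbb Q$-Fano variety admits a Kähler–Einstein metric. This contains the theorem of Li, Tian and Wang on admissible $\mathbb Q$-Fano varieties. The proof does not use Cheeger–Colding theory, higher rank finite generation, or the boundedness of complements or of Fano varieties. Its main point is that the positive values of the $\beta$-invariant on a K-semistable Fano variety are bounded away from zero.

## 1. Introduction

A $\mathbb Q$-Fano variety is a complex projective klt variety $X$ with $-K_X$ ample. If $X$ has a Kähler–Einstein metric, then it is K-polystable [Be]. The converse is the Yau–Tian–Donaldson conjecture. It was proved for smooth $X$ in [CDS, Ti]. Li, Tian and Wang [LTW1] proved it for *admissible* $X$, that is, when some log resolution has non-positive discrepancies and a relatively ample negative combination of its exceptional divisors. Our argument does not need this hypothesis.

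**Theorem 1.1.** *A K-polystable $\mathbb Q$-Fano variety $X$ admits a Kähler–Einstein metric: there is a continuous psh metric $\varphi$ on $-K_X$, smooth on $X^{\rm reg}$, with $(dd^c\varphi)^n=e^{-\varphi}$.*

The proof has three steps. Let $T\subset\operatorname{Aut}(X)$ be a maximal torus.

**Step 1.** If a prime divisor $E$ over $X$ has $\beta(E)<1/2$, we bound the Cartier index of the *total space* of its test configuration. Since $\beta(E)$ is an intersection number on this space, it is either zero or at least a fixed $\varepsilon_0>0$.

**Step 2.** We turn this gap into a linear lower bound for $\beta$ modulo $T$. A divisor violating the bound can be replaced by one that is monomial in coordinates of bounded degree. Dirichlet approximation of its weights then contradicts the gap.

**Step 3.** If there is no Kähler–Einstein metric, the Ding functional stays bounded above along a ray. We take the Legendre transform of this ray in the time and torus variables together. Step 2 makes the transform integrable, which gives a contradiction.

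Theorem 1.1 is known in this generality. The shortest existing route that we know has two parts.

- Liu, Xu and Zhuang [LXZ] show that K-polystability implies reduced uniform K-stability. They start from quasi-monomial minimizers, whose existence [BLX] rests on Birkar's boundedness of complements [Bi], and prove finite generation for them. The finite generation was reproved in [XZ2, Ch].
- Li [Li2], building on [BBJ, LTW2], deduces the existence of the metric. Darvas and Zhang [DZ] simplified this part for discrete automorphism groups.

Sections 3 and 4 replace the first part, and Section 5 replaces the second. The minimal model program enters only through finite generation for a single divisor [BCHM]. We do not recover the results of [LTW1] on metric completions, or finite generation for irrational valuations.

Several ideas are borrowed. Lemma 2.2 and Corollary 2.3 are known [Fu, Li1, BLX]. Bases compatible with two filtrations come from [AZ], and their use in Lemma 4.2 is modelled on [LXZ]; see also [BLXZ]. Bounding Cartier indices by volumes goes back to [Liu] and [XZ1, Corollary 1.4], for which Lemma 3.2 is an elementary substitute. Section 5 follows the strategy of [BBJ, DZ] and uses Legendre transforms as in [RW]. Proposition 3.4, the Diophantine argument of Section 4, and the treatment of the torus in Section 5 appear to be new.

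Section 2 states the results we quote. Sections 3, 4 and 5 carry out the three steps.

## 2. Preliminaries

Put $n=\dim X$, $L=-K_X$, $V=L^n$ and $\theta=1/(2n+4)$. Fix $\ell$ with $\ell L$ very ample. The degrees $k,m,M$ are always multiples of $\ell$. Write $R_m=H^0(X,mL)$ and $N_m=\dim R_m$. Fix a torus $T\subset\operatorname{Aut}(X)$ of maximal dimension $r$, with compact part $T_c$. It acts canonically on $L$. For divisors, "invariant" means $T$-invariant.

### 2.1. Basis divisors and thresholds

For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy and put
$$S(E)=\frac1V\int_0^\infty\operatorname{vol}(L-xE)\,dx,\qquad \beta(E)=A(E)-S(E).$$
An *$m$-basis divisor* is $D=\frac1{mN_m}\sum\operatorname{div}s_i$, where $(s_i)$ is a basis of $R_m$. An *invariant* one is built from $T$-eigenvectors. A basis is *compatible* with a filtration if each step is spanned by part of the basis. Two filtrations always have a common compatible basis, and it can be made of eigenvectors if both are $T$-stable.

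The maximum $S_m(E)$ of $\operatorname{ord}_ED$ is attained by the bases compatible with $\operatorname{ord}_E$. All these invariants extend linearly to multiples of $\operatorname{ord}_E$.

We quote four algebraic results.

**(A1)** [BJ, §3, Corollary 3.6] We have $S_m(E)\to S(E)$. There are rational numbers $c_m<1$, tending to $1$, such that $c_mS_m(E)<S(E)$ for all $E$ once $m$ is large.

**(A2)** [BCHM, Corollaries 1.4.3 and 1.3.2] If $(X,B)$ is klt, $-(K_X+B)$ is ample and $A_{X,B}(E)<1$, then $\bigoplus_{m,j\ge0}\{s\in R_m:\operatorname{ord}_Es\ge j\}$ is finitely generated.

**(A3)** [Am] For an algebraic family $(D_b)$ of effective Cartier divisors on a klt variety, $(x,b)\mapsto\operatorname{lct}_x(D_b)$ is Zariski lower semicontinuous. Also, the thresholds in a bounded family of divisors, effective or not, take finitely many values. (Resolve the generic member and use noetherian induction.)

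**(A4)** [JM, Corollary 2] On a normal $\mathbb Q$-Gorenstein variety, multiplier ideals satisfy
$$\mathcal J\big((\mathfrak a_1+\dots+\mathfrak a_p)^\lambda\big)=\sum_{\lambda_1+\dots+\lambda_p=\lambda}\mathcal J(\mathfrak a_1^{\lambda_1}\cdots\mathfrak a_p^{\lambda_p}).$$

**Lemma 2.1.** *Fix $k$ and let $m$ be large. For any $E$ and any nonzero $s\in R_k$, there is an $m$-basis divisor $D$ with $\operatorname{ord}_ED=S_m(E)$ and $c_mD\ge\frac{2\theta}k\operatorname{div}s$. If $E$ is invariant and $s$ is an eigenvector, $D$ can be taken invariant.*

*Proof.* Take a basis compatible with $\operatorname{ord}_E$ and with the filtration $s^jR_{m-jk}$. Then $D\ge\frac1{mN_m}\big(\sum_{j\ge1}N_{m-jk}\big)\operatorname{div}s$. The coefficient tends to $\frac1{(n+1)k}>\frac{2\theta}k$. ∎

### 2.2. K-polystability

Let $(\mathcal X,\mathcal L)$ be a normal test configuration, with compactification $\overline{\mathcal X}\to\mathbb P^1$. Its CM weight is
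$$\mathrm{CM}=\frac{n\,\overline{\mathcal L}^{\,n+1}}{(n+1)V}+\frac{\overline{\mathcal L}^{\,n}\cdot K_{\overline{\mathcal X}/\mathbb P^1}}V .$$
The variety $X$ is *K-semistable* if always $\mathrm{CM}\ge0$. It is *K-polystable* if, in addition, equality holds only for products.

The *Rees algebra* of $E$ is the $\mathbb C[z]$-algebra
$$\bigoplus_{m\ge0,\ j\in\mathbb Z}z^{-j}\{s\in R_m:\operatorname{ord}_Es\ge j\}.$$
For nonzero $s\in R_m$ put $\bar s=z^{-\operatorname{ord}_Es}s$.

**Lemma 2.2.** *Let $(X,B)$ be lc with $B\ge0$, $B\sim_{\mathbb Q}cL$ and $c\le1$. Suppose $a:=A_{X,B}(E)<1$. Then the Proj of the Rees algebra of $E$ is a klt test configuration $\mathcal X$ with integral central fibre $X_0$, and*
$$\mathrm{CM}=\beta(E)=-\frac{(-K_{\overline{\mathcal X}/\mathbb P^1})^{n+1}}{(n+1)V}.\tag{2.1}$$
*Moreover $(\mathcal X,(1-a)X_0+\bar B)$ is lc, where $\bar B$ is the closure of $B\times\mathbb C^*$.*

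*Proof.* After adding a general divisor to $B$, we may assume $c=1$. Finite generation follows from (A2) applied to $(1-\varepsilon)B$. The associated graded ring is a domain, so $X_0$ is integral and $\mathcal X$ is normal. The polarization and $-K_{\mathcal X}$ differ by a multiple of $X_0$, so $K_{\mathcal X}$ is $\mathbb Q$-Cartier.

The valuation $\operatorname{ord}_{X_0}$ is the monomial extension of $\operatorname{ord}_E$ with $z\mapsto1$. It has log discrepancy $A(E)+1$ over $X\times\mathbb A^1$. For large divisible $m$ and a compatible basis $(s_i)$, the sections $z^{mA(E)}\bar s_i$ are therefore a $\mathbb C[z]$-basis of $H^0(\mathcal X,-mK_{\mathcal X/\mathbb A^1})$. The direct image on $\mathbb P^1$ thus has degree $mN_m(S_m(E)-A(E))$, and Riemann–Roch gives (2.1).

The pair $(X\times\mathbb A^1,\,X\times0+B\times\mathbb A^1)$ is lc and log Calabi–Yau, and $X_0$ has log discrepancy $a$ for it. So it is crepant birational to $(\mathcal X,(1-a)X_0+\bar B)$, which is therefore lc. Since $a<1$ and $\mathcal X\setminus X_0$ is klt, $\mathcal X$ is klt. ∎

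**Corollary 2.3.** *If $X$ is K-semistable and $m$ is large, then $(X,c_mD)$ is klt for every $m$-basis divisor $D$. In particular $\beta\ge0$.*

*Proof.* Otherwise let $E$ compute $c=\operatorname{lct}(D)\le c_m$. Then $\beta(E)\le c_mS_m(E)-S(E)<0$, which contradicts Lemma 2.2 for $B=cD$. Hence $A>c_mS_m$, and we let $m\to\infty$. ∎

### 2.3. The torus action

The field $\mathbb C(X)$ is generated over $\mathbb C(X)^T$ by $r$ algebraically independent eigenfunctions. Resolving a rational section of the quotient map, we get a smooth projective variety $Z$ of dimension $d=n-r$ and a morphism $\sigma:Z\to X$ such that
$$\pi:Z\times T\to X,\qquad(w,g)\mapsto g\cdot\sigma(w)$$
is birational. Write $\pi^*K_X=K_{Z\times T}+\Delta\times T$. Then $(Z,\Delta)$ is sub-klt and $K_Z+\Delta\sim_{\mathbb Q}-\sigma^*L$.

For a prime divisor $F$ over $Z$, we write $A(F),S(F),S_m(F),\beta(F)$ for the invariants of $F\times T$. Thus $A(F)=A_{Z,\Delta}(F)$, and $\operatorname{ord}_{F\times T}D=\operatorname{ord}_F\sigma^*D$ for invariant $D$.

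Any finitely many elements of $\mathbb C(Z)$ are quotients of eigenvectors of a common weight in some $R_M$. Indeed, their common denominators in $R_M$ form a $T$-stable subspace, which is nonzero for large $M$.

If $E$ is invariant, the restriction $v$ of $\operatorname{ord}_E$ to $\mathbb C(Z)$ is trivial or a multiple of some $\operatorname{ord}_F$. In the trivial case put $A(v)=\beta(v)=0$. Let $m\alpha_m$ be the average weight of $T$ on $R_m$.

**Lemma 2.4.** *If $X$ is K-semistable, then $\alpha_m\to0$ and $\beta(E)=\beta(v)$.*

*Proof.* Denote the characters of $T$ by $\chi^\alpha$. By invariance there is $\xi\in\mathbb Z^r$ with
$$\operatorname{ord}_E\Big(\sum f_\alpha\chi^\alpha\Big)=\min\big(v(f_\alpha)+\langle\alpha,\xi\rangle\big).$$
So $E$ is monomial in $F$ and the toric boundary of $(\mathbb P^1)^r$. An eigenvector of weight $\alpha$ in $R_m$ is the product of $\chi^\alpha$, a rational section of $-mK_Z$, and the invariant section of $-mK_T$. For an invariant $m$-basis divisor $D$ this gives
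$$A(E)-\operatorname{ord}_ED=A(v)-v(\sigma^*D)-\langle\alpha_m,\xi\rangle .$$
Choose $D$ compatible with both valuations. We get $\beta(E)=\beta(v)-\lim\langle\alpha_m,\xi\rangle$. Taking $v$ trivial and $\xi$ arbitrary, Corollary 2.3 forces $\alpha_m\to0$. ∎

### 2.4. Energy functions

We use the normalization $dd^c\log|z|^2=\delta_0$. A psh metric $\varphi$ on $L$ defines a measure $e^{-\varphi}$ on $X$. Fix a $T_c$-invariant Fubini–Study metric $\varphi_0$. Let $\mathbf E$ be the Monge–Ampère energy, with $\mathbf E(\varphi_0)=0$ and $\mathbf E(\varphi+c)=\mathbf E(\varphi)+c$. Put $\mathcal E^1=\{\mathbf E>-\infty\}$ and
$$\mathbf D(\varphi)=-\mathbf E(\varphi)-\log\int_Xe^{-\varphi}.$$
A family $(\varphi_t)$ is a *subgeodesic* if $\varphi_{-\log|z|^2}$ is psh jointly in $(x,z)$. Facts (P1)–(P3) below are in [BBGZ, BBEGZ]; the convexity of $\mathbf D$ is due to Berndtsson [Bn].

**(P1)** $\mathbf E$ is increasing, upper semicontinuous in $L^1$, and continuous along decreasing sequences. The function $\sup(\varphi-\varphi_0)$ is continuous in $L^1$, and its level sets are compact. On $\{\varphi\le\varphi_0,\ \mathbf E\ge-C\}$, the integral $\int e^{-\varphi}$ is finite and continuous in $L^1$.

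**(P2)** Two bounded psh metrics are joined by a geodesic, the largest subgeodesic whose boundary values lie below them. Along it $\mathbf E$ is affine and $\mathbf D$ is convex. For a locally bounded subgeodesic $\Psi$, the measure $(n+1)V\,dd^c_z\mathbf E(\Psi)$ is the push-forward of $(dd^c\Psi)^{n+1}$.

**(P3)** Let $P$ denote the psh envelope. For $\varphi\in\mathcal E^1$ and continuous $f$, the derivative of $\mathbf E(P(\varphi+sf))$ at $s=0$ is $V^{-1}\int f\,(dd^c\varphi)^n$. A solution in $\mathcal E^1$ of $(dd^c\varphi)^n=e^{-\varphi}$ is continuous, and smooth on $X^{\rm reg}$.

**(P4)** [BEGZ, §1] The non-pluripolar mass of a closed positive $(1,1)$-current on a projective manifold is at most the volume of its class.

**(P5)** [BBJ, Appendix B], [DZ, §2.2] Let $\nu$ be a measure on $Z$ with local density $|f_\Delta|^{-2}$ times a smooth positive function. Let $\psi$ be quasi-psh, with generic Lelong numbers $\operatorname{ord}_F\psi$. Then
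$$\sup\Big\{p:\int_Ze^{-p\psi}d\nu<\infty\Big\}=\inf_F\frac{A(F)}{\operatorname{ord}_F\psi}>0 .$$

For $y\in\mathbb R^r$ define $g_y\in T$ by $\chi^\alpha(g_y)=e^{\langle\alpha,y\rangle/2}$. The difference $\mathbf E(g_y^*\varphi)-\mathbf E(\varphi)$ is independent of $\varphi$ and linear in $y$. Up to sign its gradient is the Futaki character $\lim\alpha_m$ (see [Be]). By Lemma 2.4, $\mathbf E$ and $\mathbf D$ are therefore $T$-invariant when $X$ is K-semistable.

## 3. Discreteness of $\beta$-invariants

### 3.1. Cartier indices and thresholds

Let $x\in W$ be a closed point of a klt variety of dimension $N$.

**Lemma 3.1.** *Suppose the nonzero germs $f_1,\dots,f_p$ all have $\operatorname{lct}_x\le c$. Then the ideal they generate has $\operatorname{lct}_x\le Nc$.*

*Proof.* Let $\Pi\subset[0,c]^p$ be the polytope of all $t\ge0$ such that $(W,\sum t_i\operatorname{div}f_i)$ is lc at $x$. For $a\in\mathbb Q_{>0}^p$ put
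$$h(a)=\inf\{A_W(v):v(f_i)\ge a_i\text{ for all }i\},$$
where $v$ runs over the multiples of divisorial valuations whose centre contains $x$. If all $q/a_i$ are integers, then $h(a)=q\operatorname{lct}_x(f_1^{q/a_1},\dots,f_p^{q/a_p})$. In a local ring, a sum of ideals is trivial exactly when one summand is. Hence (A4) gives
$$h(a)=\max_{t\in\Pi}\langle a,t\rangle .$$

On the other hand, we may restrict $v$ to the monomial valuations on a fixed log resolution of $\prod f_i$. Then $h(a)$ is the least value of finitely many linear programs, each in at most $N$ non-negative unknowns. Each minimum is attained at a vertex, which is cut out by at most $N$ constraints. So $h(a)$ always equals one of finitely many linear forms, each involving at most $N$ of the $a_i$.

Compare the two descriptions on an open cone where $h$ is linear. There $h(a)=\langle a,t\rangle$ for some $t\in\Pi$ with at most $N$ nonzero entries. Thus $h(a)\le Nc\max a_i$ on these cones, and everywhere by continuity. Take $a=(1,\dots,1)$. ∎

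**Lemma 3.2.** *Let $\iota$ be the Cartier index of $K_W$ at $x$. There is a constant $C$ with the following property. For every integer $q\ge1$, each finite-dimensional subspace $U\subset\mathcal O_{W,x}$ with $\iota\dim U>\binom{q+N-1}N$ contains some $f\ne0$ with*
$$\operatorname{lct}_x(f)^{-1}\ge q/N^2-C .$$

*Proof.* Let $x'\in W'$ be the index-one cover. It is klt and étale in codimension one, and its Galois group $\mu_\iota$ fixes $x'$. Choose a nonzero germ $e_j$ in each of the $\iota$ eigenspaces of $\mathcal O_{W',x'}$, and put $U'=\bigoplus e_jU$.

At every smooth point near $x'$, a dimension count gives a nonzero element of $U'$ of multiplicity at least $q$. Its threshold there is at most $N/q$. By (A3) and the properness of $\mathbb P(U')$, some nonzero $f'=\sum e_jf_j\in U'$ has $\operatorname{lct}_{x'}(f')\le N/q$.

The Galois conjugates of $f'$ have the same threshold, and each $e_jf_j$ is a linear combination of them. Choose $j$ with $f_j\neq0$. Lemma 3.1 gives $\operatorname{lct}_{x'}(e_jf_j)\le N^2/q$. Now $\operatorname{lct}^{-1}$ is subadditive under products, and $\operatorname{lct}_{x'}(f_j)=\operatorname{lct}_x(f_j)$. So $C=\max_j\operatorname{lct}_{x'}(e_j)^{-1}$ works. ∎

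### 3.2. The gap

**Lemma 3.3.** *Let $\mathcal X$ be as in Lemma 2.2. Let $U$ be a finite-dimensional $\mathbb C^*$-stable space of elements of degree $k$ in the Rees algebra. If $(\mathcal X,c\operatorname{div}f)$ is lc along $X_0$ for every $\mathbb C^*$-eigenvector $f\in U$, then the same holds for every nonzero $f\in U$.*

*Proof.* Consider the pairs $(x,[f])\in X_0\times\mathbb P(U)$ at which the condition fails. By (A3), applied to a fixed power of $f$, they form a closed $\mathbb C^*$-stable set. If it were nonempty, it would contain a fixed point. ∎

**Proposition 3.4.** *Let $X$ be K-semistable. There is $\varepsilon_0>0$ such that every prime divisor $E$ over $X$ with $\beta(E)<\varepsilon_0$ has $\beta(E)=0$ and defines a test configuration as in Lemma 2.2.*

*Proof.* Suppose $\beta(E)<1/2$. Given a nonzero $s\in R_k$, take $m$ large and $D$ as in Lemma 2.1. The pair $(X,c_mD)$ is klt, and $E$ has log discrepancy $A(E)-c_mS_m(E)<1/2$ for it. By Lemma 2.2, $E$ defines a test configuration $\mathcal X$, and
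$$\Big(\mathcal X,\ \tfrac12X_0+\tfrac\theta k\operatorname{div}\bar s\Big)\text{ is lc for all $k$ and all nonzero }s\in R_k.\tag{3.1}$$

Take $k$ so divisible that the elements of degree $k$ are sections of a line bundle on $\mathcal X$. Let $(s_i)$ be a basis of $R_k$ compatible with $E$, and put
$$U=\operatorname{span}\{z^j\bar s_i:0\le j<k\},\qquad\dim U=kN_k .$$
Every $\mathbb C^*$-eigenvector in $U$ has the form $z^j\bar s$ with $0\le j<k$. By (3.1) and Lemma 3.3, $\operatorname{lct}_x(f)\ge\theta/k$ for all $x\in X_0$ and all nonzero $f\in U$.

Fix $x\in X_0$, let $\iota$ be the index of $K_{\mathcal X}$ at $x$, and put $N=n+1$. Let $q=N^2k/\theta+O(1)$ be the least integer with $q/N^2-C>k/\theta$. Lemma 3.2 forces $\iota\,kN_k\le\binom{q+N-1}N$. Letting $k\to\infty$ gives
$$\iota\le\frac{(N^2/\theta)^N}{NV}.$$
This bound does not depend on $E$ or $x$. So $IK_{\overline{\mathcal X}}$ is Cartier for an integer $I$ depending only on $X$. By (2.1), $(n+1)VI^{n+1}\beta(E)$ is an integer, and it is non-negative by Corollary 2.3. Take $\varepsilon_0=\min\{\frac12,\ ((n+1)VI^{n+1})^{-1}\}$. ∎

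**Corollary 3.5.** *If $X$ is K-polystable, then $\beta(F)\ge\varepsilon_0$ for every prime divisor $F$ over $Z$.*

*Proof.* Otherwise $E=F\times T$ defines a test configuration with $\mathrm{CM}=0$, so $X_0\cong X$. The torus $T\times\mathbb C^*$ acts on $X_0$. Since $\operatorname{ord}_F$ is nontrivial on $\mathbb C(Z)$, there are two eigenvectors of the same degree and $T$-weight with different orders along $E$. Also, the differences of $T$-weights have rank $r$. So the differences of $(T\times\mathbb C^*)$-weights in the associated graded ring have rank $r+1$, and the action has finite kernel. This contradicts the maximality of $r$. ∎

## 4. Uniform stability modulo the torus

From now on $X$ is K-polystable. In this section $\Gamma$ denotes any divisor of the form
$$\Gamma=\tfrac1M(\operatorname{div}f-\operatorname{div}f'),\qquad f,f'\in R_M\text{ eigenvectors of the same weight}.$$

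**Proposition 4.1.** *There is $\eta>0$ such that $\beta(E)\ge\eta\operatorname{ord}_E\Gamma$ for all invariant $E$ and all $\Gamma$.*

If $d=0$ then $\Gamma=0$, so assume $d\ge1$. The space $R_k$ has $O(k^r)$ weights and dimension of order $k^n$. We can therefore fix $k$ and a weight space $U_k\subset R_k$ with
$$\dim U_k>(nk/\theta+1)^{d-1}.\tag{4.1}$$
Call an invariant divisor $E$ *monomial* if there are nonzero $s_0,\dots,s_d\in U_k$ such that the functions $h_i=s_i/s_0$ form a transcendence basis of $\mathbb C(Z)$ and $\operatorname{ord}_E$ restricts to a monomial valuation on $\mathbb C(h_1,\dots,h_d)$. The proposition follows from the next two lemmas, with $\eta=\min\{\theta,\eta_0\}$.

### 4.1. Reduction to monomial divisors

**Lemma 4.2.** *Let $0<\eta\le\theta$. If $\beta(E_0)<\eta\operatorname{ord}_{E_0}\Gamma$ for some invariant $E_0$, then the same inequality holds for some monomial $E$.*

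*Proof.* Take $m$ so large that Lemma 2.1 applies in degrees $k$ and $M$, and that $A(E_0)-c_mS_m(E_0)<\eta\operatorname{ord}_{E_0}\Gamma$. For each invariant $m$-basis divisor $D$, consider the largest $\lambda$ for which $(X,c_mD+\lambda\Gamma)$ is sub-lc. It is positive by Corollary 2.3, and it takes finitely many values by (A3). Let $\lambda$ now denote the smallest value. Testing with $E_0$ shows $\lambda<\eta$.

Choose $D$ attaining $\lambda$, and a divisor $E$ that computes the threshold on an equivariant log resolution. Then $E$ is invariant and $\operatorname{ord}_E\Gamma>0$. Minimality of $\lambda$ forces $\operatorname{ord}_ED=S_m(E)$. Hence
$$\beta(E)<A(E)-c_mS_m(E)=\lambda\operatorname{ord}_E\Gamma<\eta\operatorname{ord}_E\Gamma .$$
Moreover, $E$ is an lc place of the sub-lc pair $(X,c_mD'+\lambda\Gamma)$ for *every* invariant $m$-basis divisor $D'$ with $\operatorname{ord}_ED'=S_m(E)$. It remains to show that $E$ is monomial.

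Let $s\in U_k$ be nonzero. Apply Lemma 2.1 to $f'$ and to $s$, obtaining $D_1$ and $D_2$. Since $\lambda<\theta$,
$$B=\tfrac{c_m}2(D_1+D_2)+\lambda\Gamma\ \ge\ \tfrac\theta k\operatorname{div}s .$$
So $B$ is effective, $B\sim_{\mathbb Q}c_mL$, and $(X,B)$ is lc with $E$ as an lc place. By Lemma 2.2, $E$ defines a test configuration $\mathcal X$, and $(\mathcal X,X_0+\frac\theta k\operatorname{div}\bar s)$ is lc.

Let $(s_i)$ be a basis of $U_k$ compatible with $E$, and let $\bar U$ be the span of the $\bar s_i$. Restriction to $X_0$ is injective on $\bar U$. The $\mathbb C^*$-eigenvectors of $\bar U$ have the form $\bar s$, and $k/\theta$ is an integer. Lemma 3.3, applied to $z^{k/\theta}\bar U$, shows that $(\mathcal X,X_0+\frac\theta k\operatorname{div}g)$ is lc along $X_0$ for every nonzero $g\in\bar U$. Fix a general point of $X_0$. By adjunction, every such $g|_{X_0}$ has multiplicity at most $nk/\theta$ there.

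Let $e$ be the dimension of the image of $X_0$ under the linear system $\bar U$. At a general point this map is a submersion onto its image. Vanishing to order greater than $nk/\theta$ therefore imposes at most $(nk/\theta+1)^e$ conditions on $\bar U$. By (4.1), $e\ge d$.

After reordering, the functions $\bar s_i/\bar s_0=z^{-\operatorname{ord}_Eh_i}h_i$, for $1\le i\le d$, are thus algebraically independent on $X_0$. So the terms of lowest order in a polynomial in the $h_i$ cannot cancel. This means that $E$ is monomial. ∎

### 4.2. Diophantine approximation

Fix a projectively normal embedding of $Z$, with hyperplane class $H$, such that $H-\ell\sigma^*L$ is very ample. Say that $h\in\mathbb C(Z)^*$ has *height at most $j$* if it is a quotient of two sections of $jH$. A quotient of eigenvectors of the same weight in $R_M$ has height at most $M$.

**Lemma 4.3.** *There is $\eta_0>0$ such that $\beta(E)\ge\eta_0\operatorname{ord}_E\Gamma$ for all monomial $E$ and all $\Gamma$.*

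*Proof.* The constants $C$ below depend only on $X,Z,\sigma,H$ and $k$. Let $h_1,\dots,h_d$ be the coordinates attached to $E$. For $p\in\mathbb Q^d$, let $v_p$ be the monomial valuation of $\mathbb C(h_1,\dots,h_d)$ with weights $p$. Let $\mathcal V_p$ be the finite set of its extensions to $\mathbb C(Z)$. Write $|p|$ for the sup norm.

*A Lipschitz estimate.* Let $h$ have height at most $j$, and put $\rho_h(p)=\min_{v\in\mathcal V_p}v(h)$. Let $\sum_{i=0}^eP_i(h_1,\dots,h_d)h^i=0$ be the irreducible relation. By Bézout's theorem on $Z$, its degree in each of $h_1,\dots,h_d$ is at most $Cj$. Likewise $[\mathbb C(Z):\mathbb C(h_1,\dots,h_d)]\le C$. The Newton polygon gives
$$\rho_h(p)=\min_{i<e}\frac{v_p(P_i)-v_p(P_e)}{e-i}.$$
So $\rho_h$ is positively homogeneous, and
$$|\rho_h(p)-\rho_h(p')|\le Cj\,|p-p'|.\tag{4.2}$$

*Log discrepancies.* Let $D$ be an invariant $m$-basis divisor. Since $K_Z+\Delta+\sigma^*D\sim_{\mathbb Q}0$, there is a rational $j$-canonical form $\omega$ with divisor $-j(\Delta+\sigma^*D)$. Put
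$$\Omega=d\log h_1\wedge\dots\wedge d\log h_d,\qquad h=\omega/\Omega^j .$$
The zero divisor of $h$ is at most $j(\Delta_-+\sum_{i=0}^d\operatorname{div}\sigma^*s_i)$, where $\Delta_-$ is the negative part of $\Delta$. So $h$ has height at most $Cj$.

Let $p\in\mathbb Z^d\setminus0$ and $v\in\mathcal V_p$. The bound on the field degree gives $v=b\operatorname{ord}_F$ with $b\ge1/C$. In particular $\beta(v)\ge\varepsilon_0/C$ by Corollary 3.5. The form $\Omega$ has a simple pole along $F$, as one sees after a monomial change of coordinates taking $p$ to $(p_1,0,\dots,0)$. Therefore
$$v(h)/j=A(v)-v(\sigma^*D).\tag{4.3}$$

*Approximation.* Let $v\in\mathcal V_{p_E}$ be the restriction of $\operatorname{ord}_E$. If $p_E=0$, then $\operatorname{ord}_E\Gamma=0$ and there is nothing to prove. Otherwise, for any integer $Q\ge2$, Dirichlet's theorem gives an integer $1\le q\le Q^d$ and $p\in\mathbb Z^d\setminus0$ with
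$$\Big|\,p-q\,\frac{p_E}{|p_E|}\Big|\le\frac1Q .$$
Choose $D$ with $v(\sigma^*D)=S_m(v)$. By (4.2) and (4.3),
$$\min_{v'\in\mathcal V_p}\big(A(v')-S_m(v')\big)\le\frac{\rho_h(p)}j\le\frac q{|p_E|}\big(A(v)-S_m(v)\big)+\frac CQ .$$
The set $\mathcal V_p$ is finite and independent of $m$. Letting $m\to\infty$ and using Lemma 2.4, we get
$$\frac{\varepsilon_0}C\le\frac{Q^d\beta(E)}{|p_E|}+\frac CQ .$$
Fix $Q\ge2C^2/\varepsilon_0$. This bounds $\beta(E)/|p_E|$ below by a positive constant independent of $E$. Finally, (4.2) gives $M\operatorname{ord}_E\Gamma\le-\rho_{f'/f}(p_E)\le CM|p_E|$. ∎

**Corollary 4.4.** *There is $\eta'>0$ such that $\beta(F)\ge\eta'\operatorname{ord}_F\psi$ for every $F$ over $Z$ and every $\sigma^*dd^c\varphi_0$-psh function $\psi$.*

*Proof.* The homogeneous coordinates of $Z$ are proportional to eigenvectors of a common weight in a fixed $R_M$. So for $G,G'\in|jH|$, the divisor $(G-G')/(jM)$ has the form $\sigma^*\Gamma$. Choose $G'$ not containing the centre of $F$. Proposition 4.1 then gives $\beta(F)\ge\eta\operatorname{ord}_F(G)/(jM)$.

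The class $\sigma^*L-(\operatorname{ord}_F\psi)F$ is pseudoeffective, so $H-(\operatorname{ord}_F\psi)F$ is big. Hence some $G$ has $\operatorname{ord}_FG\ge j\operatorname{ord}_F\psi$, and $\eta'=\eta/M$ works. ∎

## 5. Existence of Kähler–Einstein metrics

### 5.1. A destabilizing ray

**Proposition 5.1.** *Suppose $X$ has no Kähler–Einstein metric. Then there is a $T_c$-invariant subgeodesic $(\varphi_t)_{t>0}$ such that, for all $t>0$ and $y\in\mathbb R^r$:*

*(a) $\varphi_t\le\varphi_0$ and $\mathbf E(\varphi_t)\ge-t$;*

*(b) $\int_Xe^{-\varphi_t}\ge e^{t-\mathbf D(\varphi_0)}$;*

*(c) $\sup_X(g_y^*\varphi_t-\varphi_0)\ge0$.*

*Proof.* Take a minimizing sequence $\varphi^j$ for $\mathbf D$ among bounded $T_c$-invariant psh metrics, with $\mathbf D(\varphi^j)\le\mathbf D(\varphi_0)$. For fixed $j$, the quantity $\sup(g_y^*\varphi^j-\varphi_0)$ is at least $\mathbf E(\varphi^j)$ for all $y$. After translating by $T$ and adding a constant, we may therefore assume
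$$\sup(\varphi^j-\varphi_0)=0,\qquad\sup(g_y^*\varphi^j-\varphi_0)\ge-1\quad\text{for all }y .$$
Put $t_j=-\mathbf E(\varphi^j)\ge0$.

Suppose $t_j$ has a bounded subsequence. By (P1), a limit $\varphi$ minimizes $\mathbf D$ among all $T_c$-invariant elements of $\mathcal E^1$, since these are decreasing limits of bounded ones. For continuous $T_c$-invariant $f$, the function
$$s\mapsto-\mathbf E(P(\varphi+sf))-\log\int e^{-\varphi-sf}$$
is at least $\mathbf D(P(\varphi+sf))$, so it is minimal at $s=0$. By (P3), the measures $V^{-1}(dd^c\varphi)^n$ and $e^{-\varphi}/\int e^{-\varphi}$ agree on such $f$. Both are $T_c$-invariant, so they are equal. Up to a constant, $\varphi$ is then Kähler–Einstein, contrary to our assumption.

So $t_j\to\infty$. Let $(\varphi^j_t)_{0\le t\le t_j}$ be the geodesic from $\varphi_0$ to $\varphi^j$. It satisfies (a) and (b), by (P2) and convexity in $t$. Given $y$, put $a=\sup(g_{t_jy}^*\varphi^j-\varphi_0)\ge-1$. The subgeodesic
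$$t\mapsto g_{(t_j-t)y}^*\varphi^j-a+at/t_j$$
starts below $\varphi_0$ and ends at $\varphi^j$, so it lies below $\varphi^j_t$. Pulling back by $g_{ty}$ gives
$$\sup(g_{ty}^*\varphi^j_t-\varphi_0)\ge-t/t_j .$$

The paths $\varphi_t^j-\varphi_0$ are bounded in $L^1$ and convex in $t$, hence locally equi-Lipschitz as maps into $L^1$. A subsequence converges, for every $t>0$, to a subgeodesic. By (P1) the limit satisfies (a), (b) and (c). ∎

**Lemma 5.2.** *Let $E$ be a prime divisor on a resolution of $X$, given by $\{x_1=0\}$ in some unit coordinate polydisc. Let $(\phi_s)_{s>0}$ be a subgeodesic with $\phi_s\le\varphi_0+cs$ for some positive integer $c$. Suppose $\phi_s\le\varphi_0+C$ on the part of the polydisc where $|x_1|^2\le e^{-s}$. Then*
$$\limsup_{s\to\infty}\mathbf E(\phi_s)/s\le S(E).$$

*Proof.* Put $\Psi_s=\max(\varphi_0,\phi_s-1)$ for $s>0$, and $\Psi_s=\varphi_0$ for $s\le0$. With $s=-\log|z|^2$, this is a locally bounded psh metric on $X\times(\mathbb P^1\setminus0)$. It extends to a psh metric on $L\boxtimes\mathcal O(c)$, whose weight near $z=0$ is $\Psi+c\log|z|^2$.

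By the hypothesis and the maximum principle in $z$, this weight is at most $C+c\log\max(|x_1|^2,|z|^2)$ near a point of $E\times0$. So its Lelong number along the divisor $\mathcal F$ obtained by blowing up $E\times0$ is at least $c$. By (P2) and (P4),
$$(n+1)V\lim_{s\to\infty}\frac{\mathbf E(\Psi_s)}s=\int_{X\times(\mathbb P^1\setminus0)}(dd^c\Psi)^{n+1}\le\operatorname{vol}\big(L\boxtimes\mathcal O(c)-c\mathcal F\big).$$
The sections of $m$ times the last class are the sums $\sum_{j=0}^{cm}z^{cm-j}s_j$ with $s_j\in R_m$ and $\operatorname{ord}_Es_j\ge j$. Its volume is therefore $(n+1)\int_0^c\operatorname{vol}(L-xE)\,dx\le(n+1)VS(E)$. Finally, $\mathbf E(\phi_s)\le\mathbf E(\Psi_s)+1$. ∎

### 5.2. Proof of Theorem 1.1

Suppose there is no Kähler–Einstein metric, and take the ray of Proposition 5.1. For $w\in Z$, $y\in\mathbb R^r$ and $t\ge0$ put
$$u(w,y,t)=(g_y^*\varphi_t-\varphi_0)(\sigma(w)).$$
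By (a), $u(w,y,t)\le u(w,y,0)$. Pulling back by $\pi$ gives
$$\int_Xe^{-\varphi_t}=\int_{\mathbb R^r}\int_Ze^{-u(w,y,t)}\,d\nu\,dy,\tag{5.1}$$
where $\nu$ is a measure as in (P5).

For $(\alpha,\tau)\in\mathbb R^r\times\mathbb R$ define
$$\psi_{\alpha,\tau}(w)=\inf_{y\in\mathbb R^r,\ t>0}\big(u(w,y,t)-\langle\alpha,y\rangle+\tau t\big).$$
By Kiselman's minimum principle [Ki], this function is $\sigma^*dd^c\varphi_0$-psh or identically $-\infty$. It is concave in $(\alpha,\tau)$ and increasing in $\tau$. So the set $\Lambda=\{(\alpha,\tau):\psi_{\alpha,\tau}\not\equiv-\infty\}$ is convex and stable under increasing $\tau$. Since $u(w,0,t)\le0$, we have $\tau\ge0$ on $\Lambda$.

For each $w$, the function $u(w,\cdot,\cdot)$ is finite and convex on $\{t>0\}$, or identically $-\infty$ there. Legendre inversion gives
$$u(w,y,t)=\sup_{(\alpha,\tau)\in\Lambda}\big(\psi_{\alpha,\tau}(w)+\langle\alpha,y\rangle-\tau t\big),\qquad t>0.\tag{5.2}$$

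**Claim 1.** *The point $(0,1)$ is interior to $\Lambda$.*

If not, there is $(\xi,b)\ne0$ with $\langle\alpha,\xi\rangle\le b(\tau-1)$ on $\Lambda$. Letting $\tau\to\infty$ shows $b\ge0$. By (5.2),
$$u(w,y+s\xi,1+bs)\le u(w,y,1)-bs\qquad(s>0).$$
If $b>0$, this says $g_{s\xi}^*\varphi_{1+bs}\le\varphi_1-bs\le\varphi_0-bs$, contradicting (c). If $b=0$, then $u(w,\cdot,1)$ is non-increasing in the direction $\xi\neq0$. The integral (5.1) is then infinite at $t=1$, contradicting (a) and (P1).

**Claim 2.** *For every $F$ over $Z$, $\operatorname{ord}_F\psi_{0,1}\le S(F)$.*

The function $\kappa(\alpha,\tau)=\operatorname{ord}_F\psi_{\alpha,\tau}$ is finite and convex on $\Lambda$, and non-increasing in $\tau$. Put $\kappa_0=\kappa(0,1)$. By Claim 1 there are $\xi$ and $b\ge0$ with
$$\kappa(\alpha,\tau)\ge\kappa_0+\langle\alpha,\xi\rangle-b(\tau-1)\quad\text{on }\Lambda .$$
Consider the subgeodesic
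$$\phi_s=g_{s\xi}^*\varphi_{1+bs}+(\kappa_0+b)s .$$
By (a) and the $T$-invariance of $\mathbf E$, we have $\phi_s\le\varphi_0+cs$ for some $c$, and $\mathbf E(\phi_s)\ge\kappa_0s-1$. By (5.2) and $\tau\ge0$,
$$(g_y^*\phi_s-\varphi_0)(\sigma(w))\le\sup_\Lambda\big(\psi_{\alpha,\tau}(w)+\langle\alpha,y\rangle+s\kappa(\alpha,\tau)\big).\tag{5.3}$$

For $|y|\le1$ we have $\psi_{\alpha,\tau}(w)+\langle\alpha,y\rangle\le u(w,y,0)\le C$, uniformly on $\Lambda$. Take a relatively compact unit polydisc, on a model of $Z$, in which $F=\{x_1=0\}$. There the maximum principle improves this bound to
$$\psi_{\alpha,\tau}+\langle\alpha,y\rangle\le C'+\kappa(\alpha,\tau)\log|x_1|^2 .$$
So (5.3) is at most $C'$ where $|x_1|^2\le e^{-s}$ and $|y|\le1$. Lemma 5.2 applies to $E=F\times T$ and gives $\kappa_0\le S(F)$.

**Conclusion.** Claim 2 and Corollary 4.4 give
$$A(F)=S(F)+\beta(F)\ge(1+\eta')\operatorname{ord}_F\psi_{0,1}\quad\text{for all }F .$$
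By (P5), $e^{-p\psi_{0,1}}\in L^1(\nu)$ for some $p>1$. For $\lambda\in\Lambda$, concavity gives
$$\psi_{(1-\varepsilon)(0,1)+\varepsilon\lambda}\ge(1-\varepsilon)\psi_{0,1}+\varepsilon\psi_\lambda .$$
By Hölder's inequality and the positivity in (P5), the exponential of minus the left side is $\nu$-integrable for small $\varepsilon$.

Apply this to finitely many $\lambda$ near $(0,1)$, using Claim 1. We obtain $\delta>0$ such that $e^{-\psi_{\alpha,1-\delta}}\in L^1(\nu)$ for $\alpha=0$ and for $\alpha=\pm\delta e_i$, where $(e_i)$ is the standard basis of $\mathbb R^r$. For each $y$, one of these $\alpha$ has $\langle\alpha,y\rangle=\delta|y|$. So (5.2) gives
$$e^{-u(w,y,t)}\le e^{(1-\delta)t-\delta|y|}\sum_\alpha e^{-\psi_{\alpha,1-\delta}(w)} .$$
By (5.1), $\int_Xe^{-\varphi_t}\le Ce^{(1-\delta)t}$. For large $t$ this contradicts (b). ∎
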